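\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prb}[thm]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\inv}{^{-1}}
\newcommand{\ip}[1]{\langle {#1} \rangle}
\newcommand{\sm}{\smallsetminus}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\cay}{\operatorname{Cay}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\mix}{\operatorname{mix}}
\newcommand{\cin}{\operatorname{in}}
\newcommand{\cout}{\operatorname{out}}
\newcommand{\en}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}

\title{Factor of iid Cayley diagrams for regular trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Thornton showed that the $d$-regular tree has an approximate automorphism-equivariant factor of iid Cayley diagram for every group whose Cayley graph it is. We show that for $d\geq 3$ it has an exact one. In particular, the invariant proper edge $d$-coloring of the tree is a factor of iid, and so is its invariant Schreier decoration when $d$ is even. This answers questions of Lyons, of Thornton, and of Bencs, Hru\v{s}kov\'a, and T\'oth.

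More generally, every strongly ergodic $d$-regular treeing is the Schreier graph of a free action of each of these groups. If the treeing has a spectral gap, then every labelling with error $\epsilon$ is within $\epsilon^{1/3-o(1)}$ of an exact diagram.
\end{abstract}

\maketitle

\section{Introduction}

A Cayley diagram for a marked group $\Gamma$ is a way of writing generators on the edges of a graph so that each component becomes a copy of the labelled Cayley graph of $\Gamma$. On the $3$-regular tree, for instance, a diagram for $C_2^{*3}$ is a proper edge $3$-coloring, and a diagram for $C_2*\Z$ is a perfect matching together with a direction for each leftover bi-infinite path. Such things are easy to build outward from a root. Can we build them without a root, as an equivariant function of iid labels on the vertices?

It is known that we can if we tolerate a small density $\epsilon$ of errors. The natural way to remove an error is to exchange two labels along the Kempe chain that leads from it to another error. But Kempe chains don't branch, so we should expect to travel about $1/\epsilon$ steps. Halving the error this way changes a constant fraction of the labelling, and the process has no reason to converge.

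Our remedy is to stir the labelling first, by switching a random $\delta$-fraction of very long chains. This creates almost no errors. A chain which crosses a switched chain is knocked onto a neighboring track, so chains now move like random walks that turn at rate $\delta$. On an expander such a walk mixes in $L\approx\delta\inv\log(1/\epsilon)$ steps, and then about an $\epsilon L$-fraction of the errors have a chain of length $O(L)$. We fix these and stir again. With $\delta=\epsilon^{2/3}$ the price per error drops from $1/\epsilon$ to $O(L)$, and the total price is finite.

\subsection{Statement of results}

Write $T_d$ for the $d$-regular tree. Thornton proved that $T_d$ has an approximate $\aut(T_d)$-fiid Cayley diagram for each group with Cayley graph $T_d$, and asked whether it has an exact one \cite[Sections 4 and 5]{Thornton}. It does.

\begin{thm}\label{thm:fiid}
Let $d\geq 3$ and let $\Gamma$ be a marked group with $\cay(\Gamma)=T_d$. Then $T_d$ admits an $\aut(T_d)$-fiid $\Gamma$-Cayley diagram.
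\end{thm}

For $d=2$ this fails, because the iid shift is mixing. The case $\Gamma=C_2^{*d}$ says that the invariant proper edge $d$-coloring of $T_d$ is fiid. This was asked by Lyons \cite[Section 2]{Lyons} and was still listed as open in April 2026 \cite[Appendix B]{QED}. The case $\Gamma=F_{d/2}$ gives an fiid Schreier decoration, as asked for by Bencs, Hru\v{s}kov\'a, and T\'oth \cite{BHT}. The closest exact results were the fiid perfect matchings of Lyons and Nazarov \cite{LN}, which yield $d-2$ of the $d$ color classes \cite{Lyons}; the edge $(d+1)$-colorings of Cs\'oka, Lippner, and Pikhurko \cite{CLP}; and fiid balanced orientations \cite{Orienting, BHT}.

It turns out that the independence of the labels is not the point.

\begin{thm}\label{thm:treeing}
Let $d$ and $\Gamma$ be as above. Every strongly ergodic $d$-regular treeing has a measurable $\Gamma$-Cayley diagram. That is, it is the Schreier graph of a free pmp action of $\Gamma$.
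\end{thm}

Approximate edge $d$-colorings and Schreier decorations exist without any ergodicity assumption, by work of T\'oth \cite{Toth} and Greb\'ik \cite{Grebik}. Exact ones need some hypothesis, since Kun has built regular measurably bipartite treeings with no measurable perfect matching \cite{Kun}. With a spectral gap we can also say how far we have to go to reach an exact diagram.

\begin{thm}\label{thm:stable}
Let $d$ and $\Gamma$ be as above, and let $G$ be a $d$-regular treeing with spectral gap. There is a constant $C$ so that any labelling of $G$ with error $\epsilon>0$ (see Definition \ref{dfn:labelling}) agrees with a measurable $\Gamma$-Cayley diagram off a set of vertices of measure at most
\[C\epsilon^{1/3}\log^2(2/\epsilon).\]
\end{thm}

Lyons and Thornton both observed that an fiid Cayley diagram would erase the difference between two notions of factor of iid. So, we get the following.

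\begin{cor}\label{cor:transfer}
Let $d$ and $\Gamma$ be as above. A random labelling of $T_d$ with $\aut(T_d)$-invariant law is $\aut(T_d)$-fiid if and only if it is $\Gamma$-fiid.
\end{cor}

We also get K\H{o}nig's line coloring theorem for trees which are not regular.

\begin{cor}\label{cor:konig}
Let $d\geq 3$.
\begin{enumerate}
\item Every tree $T$ with degrees at most $d$ has an $\aut(T)$-fiid proper edge $d$-coloring.
\item A treeing with degrees at most $d$ has a measurable proper edge $d$-coloring provided almost every component contains a vertex of degree less than $d$.
\end{enumerate}
\end{cor}

Thus an ergodic treeing of maximum degree $d\geq3$ can only need $d+1$ colors if it is regular and not strongly ergodic. Lastly, we give a short example of a nonamenable marked group with an approximate fiid Cayley diagram but no exact one, which settles another problem from \cite{Thornton}.

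\subsection{Notation and conventions}

Throughout, $\Gamma$ is marked with a symmetric generating set $E$ of size $d\geq 3$ and $\cay(\Gamma)=T_d$. So $\Gamma$ is a free product of copies of $C_2$ and $\Z$ with the standard generators. Two generators are of the same \textbf{kind} if both or neither are involutions.

A pmp graph is a bounded degree Borel graph $G$ on a standard probability space $(X,\mu)$ which satisfies the mass transport principle. A treeing is an acyclic pmp graph. Sets and functions are measurable, functions are real-valued, and we discard invariant null sets freely. We use without comment that a Borel graph with degrees at most $k$ has a Borel proper $(k+1)$-coloring and a Borel maximal independent set \cite{KST}.

For a function $f$ and a weight $w:X\rightarrow(0,1]$, set
\[\en_G(f)=\frac12\int\sum_{y\sim x}\bigl(f(x)-f(y)\bigr)^2\,d\mu(x),\qquad \var_w(f)=\min_{a\in\mathbb R}\int w\,(f-a)^2\,d\mu.\]
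So $\en_G(\one_Z)$ is the measure of the edges leaving $Z$. We say $G$ is \textbf{strongly ergodic} if $\en_G(\one_{Z_n})\rightarrow0$ implies $\mu(Z_n)(1-\mu(Z_n))\rightarrow 0$. It has \textbf{spectral gap} if $\var_1\leq C\en_G$ for some constant $C$, which is a stronger condition.

The vertices of the Bernoulli graphing of $T_d$ are the iid $[0,1]$-labellings of the rooted tree, up to isomorphism, and its edges move the root to a neighbor. This is a $d$-regular treeing with spectral gap \cite{LN, BSV}. Its measurable labellings correspond to the $\aut(T_d)$-fiid labellings of $T_d$ \cite[Section 3]{Thornton}.

In Sections \ref{sec:chains}--\ref{sec:stir}, $G$ is a fixed strongly ergodic $d$-regular treeing on $(X,\mu)$. We write $a\lesssim b$ or $a=O(b)$ if $a\leq Cb$ for a constant $C$ depending only on $G$.

\section{Labellings and chains}\label{sec:chains}

\subsection{The space of labellings}

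We let each vertex label its own edges, and we count disagreements between neighbors.

\begin{dfn}\label{dfn:labelling}
A \textbf{labelling} $c$ measurably assigns to each $x\in X$ a bijection $c_x$ from the neighbors of $x$ to $E$. An edge $xy$ is \textbf{good} if $c_y(x)=c_x(y)\inv$, and \textbf{bad} otherwise. It is \textbf{mixed} if $c_x(y)$ and $c_y(x)$ are of different kinds.

The \textbf{error} $\err(c)$ is the probability that a uniformly random edge at a $\mu$-random vertex is bad, and $\mix(c)\leq \err(c)$ is the probability that it is mixed. We call $c$ \textbf{unmixed} if $\mix(c)=0$.
\end{dfn}

Labellings exist, since $X$ has a Borel linear order. A Cayley diagram is a labelling with error $0$. Given one, $\gamma\cdot x=c_x\inv(\gamma)$ for $\gamma\in E$ defines a pmp action of $\Gamma$ with Schreier graph $G$, and the action is free because $G$ is acyclic. For $C_2^{*d}$ and for free groups, every labelling is unmixed.

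Any weight $w:X\rightarrow(0,1]$ gives a complete metric on labellings,
\[\rho_w(c,c')=\int_{\{x:\,c_x\neq c'_x\}}w\,d\mu.\]
Since $w>0$, the distance $\rho_1$ tends to $0$ uniformly as $\rho_w$ does. Both $\err$ and $\mix$ are $2$-Lipschitz for $\rho_1$, so they are continuous for $\rho_w$. We pass to limits using a form of Ekeland's principle \cite{Ekeland}.

\begin{lem}\label{lem:descent}
Let $(M,\rho)$ be a complete metric space and let $\psi:M\rightarrow[0,\infty)$ be continuous. Suppose that whenever $\psi(c)>0$ there is $c'$ with $\psi(c')<\psi(c)$ and $\rho(c,c')\leq\psi(c)-\psi(c')$. Then every $c$ is within $\psi(c)$ of a zero of $\psi$.
\end{lem}
\begin{proof}
Write $c'\preccurlyeq c$ if $\rho(c,c')\leq\psi(c)-\psi(c')$. This relation is closed and transitive. Starting from $c_0=c$, choose $c_{n+1}\preccurlyeq c_n$ with $\psi(c_{n+1})\leq\inf\{\psi(c'):c'\preccurlyeq c_n\}+2^{-n}$. The sequence is Cauchy, and its limit satisfies $c_\infty\preccurlyeq c_n$ for all $n$. Any $c'\preccurlyeq c_\infty$ has $\psi(c')\geq\psi(c_{n+1})-2^{-n}$ for all $n$, so $\psi(c')\geq\psi(c_\infty)$. Hence $\psi(c_\infty)=0$.
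\end{proof}

\subsection{A bipartite cover and a weight}

On a bipartite graph all of our problems become edge coloring problems, so we pass to one. If $G$ has a measurable bipartition, let $H=G$ and $Y=X$. Otherwise let $Y=X\times\{0,1\}$, and let $H$ join $(x,i)$ to $(x',1-i)$ whenever $x\sim x'$. Either way $H$ is a $d$-regular treeing on a probability space $(Y,\nu)$ with a bipartition $Y=Y_0\sqcup Y_1$. The projection $\pi:Y\rightarrow X$ pushes $\nu$ to $\mu$, is an isomorphism on each component, and is injective on $Y_0$. For $Z\subseteq Y_0$ we have $\nu(Z)\leq\mu(\pi Z)\leq2\nu(Z)$.

The next proposition is a version of the fact that strong ergodicity gives a local spectral gap, due to Marrakchi \cite{Marrakchi}; see also Li, Vigolo, and Zhang \cite{LVZ}. We include a proof of the form we need.

\begin{prop}\label{prop:weight}
There is a weight $w:X\rightarrow(0,1]$ with $w(x)\lesssim w(x')$ whenever $x\sim x'$ so that, writing $w$ also for $w\circ\pi$,
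\[\var_w(f)\lesssim\en_H(f)\quad\mbox{for all bounded $f$ on $Y$.}\]
If $G$ has spectral gap, we can take $w=1$.
\end{prop}
\begin{proof}
First we check that $H$ is strongly ergodic, and has spectral gap if $G$ does. We may assume $Y=X\times\{0,1\}$. Let $\en^+(g)=\frac12\int\sum_{x'\sim x}(g(x)+g(x'))^2\,d\mu$. If $f(x,i)=h(x)+(-1)^ig(x)$, then
\[\en_H(f)=\en_G(h)+\en^+(g),\qquad\var_1(f)=\var_1(h)+\|g\|_2^2.\]

There is no sequence with $\en^+(g_n)\rightarrow0$ and $|g_n|\rightarrow1$ in $L^2$. If there were, we could take each $g_n$ to be $\pm1$-valued. Then $\en_G(g_ng_m)\rightarrow0$ as $n,m\rightarrow\infty$, so $\min_\pm\|g_n\pm g_m\|_2\rightarrow0$ by strong ergodicity. After changing signs the $g_n$ would converge to a measurable bipartition of $G$.

If $G$ has spectral gap and $g_n$ are unit vectors with $\en^+(g_n)\rightarrow0$, then $\en_G(|g_n|)\leq\en^+(g_n)$ forces $|g_n|\rightarrow1$. This is impossible, so $H$ has spectral gap. In general, suppose $f_n$ is $\pm1$-valued and $\en_H(f_n)\rightarrow0$. Then $h_n$ takes values in $\{-1,0,1\}$ and $|g_n|=1-|h_n|$. Any subsequence has a further subsequence along which $h_n$ converges to one of the constants $-1,0,1$, and we have just ruled out $0$. So $\var_1(f_n)\rightarrow0$, and $H$ is strongly ergodic.

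Next we find an expanding piece of $H$. Choose $\theta>0$ so that $\en_H(\one_Z)\geq\theta$ whenever $1/4\leq\nu(Z)\leq3/4$. The sets with $\nu(Z)\leq1/4$ and $\en_H(\one_Z)\leq\theta\nu(Z)$ are closed under increasing unions, so there is such a set $Z$ which is maximal modulo null sets. Let $B=Y\sm Z$. Suppose $Z'\subseteq B$ has $0<\nu(Z')\leq\nu(B)/2$, and the edges from $Z'$ to $B\sm Z'$ have measure at most $\theta\nu(Z')$. Then $\nu(Z\cup Z')\leq3/4$ and $\en_H(\one_{Z\cup Z'})\leq\theta\nu(Z\cup Z')<\theta$. So $\nu(Z\cup Z')<1/4$, contradicting maximality. Thus the graph induced on $B$ has positive Cheeger constant, and by Cheeger's inequality \cite{LS} it has spectral gap. That is, if $a$ is the mean of $f$ on $B$, then $\int_B(f-a)^2\lesssim\en_H(f)$.

Finally, let $B_n$ be the set of points at distance $n$ from $B$. These sets cover $Y$ by ergodicity. Put $I_n=\int_{B_n}(f-a)^2$. Each point of $B_{n+1}$ has a neighbor in $B_n$, so $I_{n+1}\leq2dI_n+4\en_H(f)$, and therefore $I_n\lesssim(2d)^n\en_H(f)$. Let $w_0=(4d)^{-n}$ on $B_n$, and let $w(x)$ be the minimum of $w_0$ on $\pi\inv(x)$.
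\end{proof}

Fix this $w$ from now on, with $w=1$ if $G$ has spectral gap. A reader who only wants Theorem \ref{thm:fiid} can read ``length'' for ``weight'' below.

\subsection{Chains}

A labelling $c$ gives each edge $yz$ of $H$ a \textbf{color} at $y$:
\[\kappa_y(z)=\begin{cases}c_{\pi y}(\pi z)&y\in Y_0\\ c_{\pi y}(\pi z)\inv&y\in Y_1.\end{cases}\]
We call an edge of $H$ good, bad, or mixed if its projection is. An edge is good exactly when it has the same color at both ends. Given distinct $s,t\in E$, let $(\cin(y),\cout(y))$ be $(s,t)$ for $y\in Y_0$ and $(t,s)$ for $y\in Y_1$. The edges with these colors at $y$ are the \textbf{in-edge} and the \textbf{out-edge} of $y$.

\begin{dfn}
An \textbf{$(s,t)$-chain} is a path $v_0,\dots,v_{j+1}$ in $H$, with $j\geq1$, so that
\begin{enumerate}
\item $v_1\in Y_0$ and $\kappa_{v_0}(v_1)=t$,
\item $v_{i-1}v_i$ is the in-edge and $v_iv_{i+1}$ is the out-edge of $v_i$ for $1\leq i\leq j$,
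\item the first and last edges are bad, and the others are good.
\end{enumerate}
Its \textbf{start} is $v_1$ and its \textbf{weight} is $\sum_{i=1}^jw(v_i)$.
\end{dfn}

A chain is determined by its start. To \textbf{switch} a path in $G$ is to exchange, at each inner vertex, the labels of the two edges of the path. Switching the projection of a chain makes its first edge good and keeps its good edges good. It doesn't matter what happens to the last edge, which was bad already.

\begin{lem}\label{lem:repair}
Suppose $s$ and $t$ are of the same kind, and $S$ is a set of starts of $(s,t)$-chains for $c$ of weight at most $L$. Then there is a labelling $c'$ with the same mixed edges as $c$ so that
\[\err(c')\leq\err(c)-\frac{\nu(S)}{7d}\quad\mbox{and}\quad\rho_w(c,c')\leq2L\nu(S).\]
\end{lem}
\begin{proof}
Project the chains to $G$. At each inner vertex a chain uses the labels $\{s,t\}$ or $\{s\inv,t\inv\}$. These two sets are equal or disjoint, because $s$ and $t$ are of the same kind. So an inner vertex and one edge of the chain at that vertex determine the other edge, and then the whole chain up to direction. It follows that every edge lies on at most $4$ chains, and that chains which share a good edge agree up to direction. Hence each chain shares an edge with at most $6$ others.

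Choose $S'\subseteq S$ with $\nu(S')\geq\nu(S)/7$ whose projected chains are edge-disjoint, and switch them all. This repairs an edge at each point of $\pi S'$ and spoils no good edge. Each label is replaced by one of the same kind. By mass transport, $\rho_w(c,c')\leq L\mu(\pi S')$.
\end{proof}

Suppose $c$ is unmixed with error $\epsilon>0$. By pigeonhole there are distinct $s,t$, necessarily of the same kind, so that
\begin{equation}\label{eq:D}
D=\{y\in Y_0:\mbox{the in-edge of $y$ has color $t$ at its other end}\}
\end{equation}
has $\nu(D)\geq\epsilon/(2d)$. Let $F(y)$ be the other end of the out-edge of $y$, defined only when this edge is good. Then $F$ is a measure preserving partial injection whose range misses $D$. This already gives the crude estimate behind the approximate theorems (compare \cite{Grebik}).

\begin{lem}\label{lem:crude}
If $c$ is unmixed with error $\epsilon>0$, there is an unmixed $c'$ with $\err(c')<\epsilon$ and $\rho_w(c,c')\lesssim\epsilon\inv(\epsilon-\err(c'))$.
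\end{lem}
\begin{proof}
The sets $F^i(D)$ are disjoint, so the $F$-orbit of a point of $D$ has average size at most $2d/\epsilon$. A finite orbit is the set of inner vertices of a chain. So Lemma \ref{lem:repair} applies with $L=2d/\epsilon$ and $\nu(S)>0$.
\end{proof}

The factor $\epsilon\inv$ just fails to be integrable at $0$. Our goal is to replace it with one that is integrable.

\section{Killed random walks}\label{sec:walks}

\subsection{A hitting lemma}

We will find short chains by running random walks which are born at bad edges and die at bad edges. A \textbf{kernel} is a function $P(y,z)\geq0$, supported on pairs at bounded distance in $H$, whose row and column sums are at most $1$. It acts by $Pf(y)=\sum_zP(y,z)f(z)$, and by mass transport its adjoint on $L^2(\nu)$ is the transpose $P^*$. Set
\[k=1-P1,\qquad k^*=1-P^*1,\qquad m=\int k\,d\nu=\int k^*\,d\nu.\]
The associated walk moves from $y$ to $z$ with probability $P(y,z)$ and dies at $y$ with probability $k(y)$. Its \textbf{weight} is $\sum_iw(y_i)$, where $y_0,y_1,\dots$ are its successive positions.

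If $w=1$ and the walk mixes quickly, we expect it to die within $T$ steps with probability about $Tm$. The next lemma gives this lower bound. The idea is to run the walk forward from its birth and backward from its death, and to show that the two distributions overlap.

\begin{lem}\label{lem:hit}
For every $\beta\in(0,1]$ there is $C$ so that the following holds. Suppose that $m>0$, $\lambda\in(0,1]$, and
\[\ip{f,(1-P)f}\geq\lambda\var_w(f)\quad\mbox{for all bounded }f.\]
Suppose $0\leq\phi\leq k^*$ and $\int\phi\geq\beta m$. Then for each integer $T\geq C\lambda\inv\log(2/m)$,
\[\int\phi(y)\,\mathbb P_y(\mbox{the walk dies, with weight at most }12T)\,d\nu(y)\geq C\inv\min(m,Tm^2).\]
\end{lem}
\begin{proof}
Let $\eta=\beta^4/100$ and $m_0=\int\phi\leq m$. Take $C\geq2/\eta$ large enough to ensure
\[\max\bigl(e^{-T},(1+2\lambda)^{-T}\bigr)\leq e^{-\lambda T}\leq(m/2)^C\leq\eta m^2/2.\]

Give the walk a bell. At $y$, with probability $w(y)/(1+w(y))$ it rings the bell and stays put, and otherwise it moves or dies according to $P$. This does not change the law of its path. Let $g_j(y)$ be the probability that the walk from $y$ dies after exactly $j$ rings, and let
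\[\alpha=\sum_{j\leq3T}\int\phi g_j.\]
We will show that $\alpha\geq\eta\min(m,Tm^2)$.

For $u\geq0$, the least nonnegative solution of $(1+w)h=u+Ph$ is
\[h=\mathcal Gu:=\sum_{n\geq0}\bigl((1+w)\inv P\bigr)^n(1+w)\inv u.\]
Conditioning on the first step gives $g_0=\mathcal Gk$ and $g_{j+1}=\mathcal G(wg_j)$. The adjoint $\mathcal G^*$ is given by the same formula with $P^*$ in place of $P$. Put $f_0=\mathcal G^*\phi$ and $f_{i+1}=\mathcal G^*(wf_i)$. Since $\mathcal G^*(w+k^*)\leq1$, we have $0\leq f_i\leq1$. Taking adjoints repeatedly,
\begin{equation}\label{eq:dual}
\int kf_i=\int\phi g_i\quad\mbox{and}\quad\int wf_ig_j=\int\phi g_{i+j+1}.
\end{equation}
Integrating the equations which define $f_i$ and $g_j$ gives
\[\int wf_i=m_0-\sum_{l\leq i}\int kf_l,\qquad\int wg_j=\int k^*\Bigl(1-\sum_{l\leq j}g_l\Bigr).\]
As $\sum_lg_l\leq1$ and $k^*\geq\phi$, it follows that for $i,j\leq3T$,
\begin{equation}\label{eq:mass}
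m_0-\alpha\leq\int wf_i\leq m_0,\qquad m_0-\alpha\leq\int wg_j\leq m.
\end{equation}

Write $\|f\|_w^2=\int wf^2$ and $\omega=\int w\leq1$, so $\var_w(f)=\|f\|_w^2-(\int wf)^2/\omega$. Multiply $(1+w)f_{i+1}=wf_i+P^*f_{i+1}$ by $f_{i+1}$, integrate, and use $2f_if_{i+1}\leq f_i^2+f_{i+1}^2$ to get
\[\|f_{i+1}\|_w^2+2\lambda\var_w(f_{i+1})\leq\|f_i\|_w^2.\]
By \eqref{eq:mass}, the numbers $x_i=\|f_i\|_w^2-m_0^2/\omega$ satisfy $x_i\leq\var_w(f_i)$. So $(1+2\lambda)x_{i+1}\leq x_i$, and $x_0\leq1$. The same argument applies to $g_j$ with $m$ in place of $m_0$. Thus, for $T\leq j<2T$,
\[\omega\|f_T\|_w^2\leq m_0^2+\eta m^2,\qquad\omega\|g_j\|_w^2\leq2m^2.\]

We may assume $\alpha\leq\eta m$. Then \eqref{eq:mass} gives $\omega\var_w(f_T)\leq\eta m^2+2m_0\alpha\leq3\eta m^2$. By Cauchy--Schwarz, for $T\leq j<2T$,
\begin{align*}
\omega\int wf_Tg_j&\geq\int wf_T\int wg_j-\omega\sqrt{\var_w(f_T)\var_w(g_j)}\\
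&\geq\bigl((\beta-\eta)^2-\sqrt{6\eta}\bigr)m^2\geq\beta^2m^2/2.
\end{align*}
Summing over these $j$ and using \eqref{eq:dual}, we get $\alpha\geq\beta^2Tm^2/2$. This proves the bound on $\alpha$.

It remains to trade rings for weight. Given the path, the numbers of rings at its positions $y_i$ are independent and geometric with means $w(y_i)$. If $N$ is their sum, then $2^{-N}$ has conditional expectation $\prod_i(1+w(y_i)/2)\inv\leq\exp(-\sum_iw(y_i)/3)$. So a path of weight more than $12T$ has $N\leq3T$ with probability at most $8^Te^{-4T}\leq e^{-T}$. The integral in the statement is therefore at least $\alpha-e^{-T}\geq\frac\eta2\min(m,Tm^2)$.
\end{proof}

\subsection{Removing mixed edges}

As a first application, we get rid of mixed edges. This is really a matching problem, so the relevant paths do branch. The argument is a weighted version of the augmenting path method of Lyons and Nazarov \cite{LN}.

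\begin{lem}\label{lem:unmix}
Any labelling $c$ with $\mix(c)=u>0$ is within $\rho_w$-distance $O(u\log(2/u))$ of an unmixed labelling.
\end{lem}
\begin{proof}
Call an edge outgoing at $y\in Y_0$ if its color at $y$ is an involution, and outgoing at $y\in Y_1$ if its color at $y$ is not. Otherwise call it incoming at $y$. An edge which is not mixed is outgoing at exactly one end. Consider the walk which picks a uniformly random outgoing edge, dies if this edge is mixed, and crosses it otherwise. The number of outgoing edges at a vertex equals the number of incoming edges at any neighbor. So we have a kernel, and $k(y)$ and $k^*(y)$ are the fractions of outgoing and of incoming edges at $y$ which are mixed. In particular $2m\geq u$. Also,
\[\ip{f,(1-P)f}=\frac12\int\sum_zP(y,z)\bigl(f(y)-f(z)\bigr)^2\,d\nu(y)+\frac12\int(k+k^*)f^2\,d\nu\gtrsim\en_H(f),\]
where we bound $(f(y)-f(z))^2$ by $2f(y)^2+2f(z)^2$ on mixed edges.

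Apply Proposition \ref{prop:weight} and Lemma \ref{lem:hit} with $\phi=k^*$. From a positive measure set of points with a mixed incoming edge, the walk can die with weight $O(\log(2/u))$. Adding this incoming edge and the fatal edge, we get a path whose first and last edges are its only mixed edges. At each inner vertex its two edges have colors of different kinds. So after we switch its projection, none of its edges are mixed.

Pass to a positive measure set of starting points for which these paths have bounded length and vertex-disjoint projections, and switch them all. The result is a labelling $c'$ with $\mix(c')<u$ and $\rho_w(c,c')\lesssim\log(2/u)(u-\mix(c'))$. Now apply Lemma \ref{lem:descent} with $\psi(c)$ a large constant times $\int_0^{\mix(c)}\log(2/v)\,dv$.
\end{proof}

\section{Stirring}\label{sec:stir}

\subsection{Lines}

We stir along Kempe chains which have been continued through the bad edges. Given a labelling $c$ and an edge $xy$, let $\tau_{xy}:E\rightarrow E$ be inversion if $xy$ is good. If $xy$ is bad, let $\tau_{xy}$ exchange $c_x(y)$ with $c_y(x)$ and fix everything else. In both cases $\tau_{xy}=\tau_{yx}$ is its own inverse and sends $c_x(y)$ to $c_y(x)$. It preserves kinds unless $xy$ is mixed.

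\begin{dfn}
A \textbf{line} of $c$ is an undirected bi-infinite path $(x_i)_{i\in\Z}$ in $G$ so that
\[c_{x_{i+1}}(x_{i+2})=\tau_{x_ix_{i+1}}\bigl(c_{x_i}(x_{i-1})\bigr)\quad\mbox{for all }i.\]
\end{dfn}

Any two edges at a vertex extend to a unique line. So each edge lies on $d-1$ lines and each vertex lies on $\binom d2$ lines. Seen in $H$, a line alternates between two colors for as long as its edges are good.

\begin{dfn}
A \textbf{round} with parameter $p$ is the following random operation. Mark each line of the current labelling independently with probability $p$. At each vertex which lies on exactly one marked line, exchange the labels of the two edges of that line. The \textbf{$(\delta,n)$-stirring} of $c$ is the result $\mathbf c$ of $n$ successive rounds with parameter $\delta/n$.
\end{dfn}

This defines a random labelling of each component separately. We will return to measurable labellings in Lemma \ref{lem:derandom}. The reason for using many small rounds is that it makes the damage negligible.

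\begin{lem}\label{lem:damage}
For each $x$, $\mathbb P(\mathbf c_x\neq c_x)\leq d^2\delta$. For each edge, with probability at least $1-d^4\delta^2/n$, it is good for $\mathbf c$ if it was good for $c$, and it is not mixed for $\mathbf c$ if it was not mixed for $c$.
\end{lem}
\begin{proof}
The first claim is a union bound. For the second, with the stated probability there is no round in which an endpoint of the edge $xy$ lies on two marked lines. Then each round either leaves both labels of $xy$ alone or replaces them with $\gamma$ and $\tau_{xy}(\gamma)$ for some $\gamma\in E$.
\end{proof}

A \textbf{local statistic} is a bounded measurable function $\Phi(x,c)$ of a point $x$ and the bijections $c_y$ for $y$ in the ball $B_R(x)$, where $R$ is fixed. As far as local statistics can tell, we can stir measurably. The proof cuts lines into finite pieces and then uses the standard trick of sharing coins between distant points, as in \cite{HLS}.

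\begin{lem}\label{lem:derandom}
For any local statistic $\Phi$ and any $\xi>0$, there is a labelling $c'$ with
\[\int\Phi(x,c')\,d\mu\geq\int\mathbb E\,\Phi(x,\mathbf c)\,d\mu-\xi.\]
\end{lem}
\begin{proof}
Since $G$ is acyclic, a line meets $B_R(x)$ in a connected set. So the law of the outcome of a round on $B_R(x)$ depends only on the labelling on $B_R(x)$. This means the expected value of $\Phi$ after one round is again a local statistic, and by induction it suffices to treat a single round.

An angle is a vertex together with two of its edges. Joining consecutive angles along each line gives a $2$-regular Borel graph. Take a Borel maximal set of angles at mutual distance more than $M$ in this graph, and call its members cuts. By mass transport, the vertices which carry a cut have measure at most $d^2/M$. Divide the angles into pieces, namely the individual cuts and the intervals between them. Pieces have size at most $2M$. So we can partition them into finitely many Borel classes in such a way that no ball of radius $R$ meets two pieces from one class.

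Toss one coin with bias $p$ for each class, and mark the angles in the successful classes. Exchange labels at each vertex with exactly one marked angle. Each of the finitely many outcomes is a measurable labelling. If $B_R(x)$ carries no cut, the outcome on $B_R(x)$ has the same law as in a true round. The remaining $x$ have measure tending to $0$ as $M\rightarrow\infty$, so for large $M$ the best outcome works.
\end{proof}

\subsection{Stirring creates short chains}

The next proposition is the heart of the argument.

\begin{prop}\label{prop:short}
There are $\epsilon_0>0$ and $K\geq1$, depending only on $G$, so that the following holds. Let $c$ be unmixed with error $\epsilon\in(0,\epsilon_0]$, let $s,t,D$ be as in \eqref{eq:D}, and set
\[\delta=\epsilon^{2/3},\qquad L=K\delta\inv\log(2/\epsilon).\]
Then for every $n$, the $(\delta,n)$-stirring $\mathbf c$ of $c$ satisfies
\[\int_D\mathbb P\bigl(y\mbox{ starts an $(s,t)$-chain for $\mathbf c$ of weight at most }L\bigr)\,d\nu(y)\gtrsim L\epsilon^2.\]
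\end{prop}
\begin{proof}
We compare the chain from $y$ with a walk defined from the colors of $c$. Throughout, $r$ ranges over $E\sm\{s,t\}$, and $\delta'=\delta(1-\delta)^{2d^2}$. At $y$ the walk does one of the following:
\begin{itemize}
\item With probability $1-(d-2)\delta$ it \textbf{goes straight}, crossing the out-edge of $y$.
\item For each $r$, with probability $\delta'$ it \textbf{turns}, crossing the edge $yy'$ with color $r$ at $y$ and then the out-edge of $y'$.
\item With the remaining probability, which is $O(\delta^2)$, it dies.
\end{itemize}
It also dies, at $y$, if the step it has chosen would cross a bad edge. Let $Uf(y)=f(F(y))$. Let $A_rf(y)=f(y')$ if $yy'$ is a good edge of color $r$. Both are $0$ where undefined. The kernel of the walk is
\[P=\bigl(1-(d-2)\delta\bigr)U+\delta'\sum_rA_rU.\]

\emph{Step 1: the walk often dies early.} Fix a bounded $f$ and write $q(V)=\ip{f,(1-V)f}$. For any contraction $V$ we have $\|f-Vf\|^2\leq2q(V)$. Since $A_r$ is self-adjoint with spectrum in $\{-1,0,1\}$,
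\[q(A_r)\leq\|f-A_rf\|^2\leq2\|f-A_rUf\|^2+2\|Uf-f\|^2\leq4q(A_rU)+4q(U).\]
The operator $U+U^*+\sum_rA_r$ is the adjacency operator of the good edges. So $2q(U)+\sum_rq(A_r)$ is obtained from $\en_H(f)$ by replacing $(f(y)-f(z))^2$ with $f(y)^2+f(z)^2$ on each bad edge, and it is at least $\en_H(f)/2$. For small $\epsilon_0$ we conclude that
\[q(P)\geq\frac\delta2\Bigl(q(U)+\sum_rq(A_rU)\Bigr)\gtrsim\delta\,\en_H(f)\gtrsim\delta\var_w(f).\]

Every step ends in the range of $F$, so $k^*=1$ on $D$. Thus
\[\epsilon/(2d)\leq\nu(D)\leq m\lesssim\epsilon+\delta^2\lesssim\epsilon.\]
Apply Lemma \ref{lem:hit} with $\phi=\one_D$ and with $T$ a suitable integer of order $\delta\inv\log(2/\epsilon)$. Note that $T\epsilon\leq1$ for small $\epsilon_0$. Measuring sets of walks by $\int_D\mathbb P_y\,d\nu$, those which die with weight at most $12T$ have mass $\gtrsim T\epsilon^2$.

Most of these die while going straight. Indeed, the density of the expected number of visits is $\sum_i(P^*)^i\one_D\leq\sum_i(P^*)^i(1-P^*1)\leq1$. So the walks which die in any other way have mass $O(\delta\epsilon+\delta^2)=O(\delta^2)$, whereas $T\epsilon^2\gtrsim\delta^2\log(2/\epsilon)$. Therefore, for small $\epsilon_0$, the walks which die while going straight and have weight at most $12T$ still have mass $\gtrsim T\epsilon^2$.

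\emph{Step 2: the chain imitates the walk.} Fix one such walk from $y\in D$. Say it goes straight $a$ times, counting the last attempt, and turns $b$ times. Its probability is $(1-(d-2)\delta)^a(\delta')^b$. Its \textbf{route} is the path made of the in-edge of $y$, the edges it crosses, and the final bad edge. The first edge crossed in each turn is a \textbf{turn edge}, and the other $a+b+1$ edges of the route are \textbf{plain}. Turn edges are vertex-disjoint. The route determines the walk, and its inner vertices have total weight $O(T)$ because $w$ changes by a bounded factor across each edge. Choose $K$ so that this weight is at most $L$. We claim that
\begin{equation}\label{eq:compare}
\mathbb P(\mbox{the route is an $(s,t)$-chain for }\mathbf c)\geq\tfrac12\bigl(1-(d-2)\delta\bigr)^a(\delta')^b.
\end{equation}
Since $y$ starts at most one $(s,t)$-chain, summing \eqref{eq:compare} over walks and integrating over $D$ will finish the proof.

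Identify the component of $y$ with its projection. Let $vv'$ be a turn edge, and suppose the labels at $v$ and $v'$ have not yet changed. Its \textbf{turn line} is the line through $vv'$ and the out-edge of $v$. As $vv'$ is good, this line continues along the in-edge of $v'$. Neither of these two further edges is on the route. So, because $G$ is acyclic, the turn line meets the route only in $v$ and $v'$. Exchanging its labels at $v$ and $v'$ makes $vv'$ the out-edge of $v$ and the in-edge of $v'$, and does not affect any other edge of the route.

Assign each turn edge to one of the $n$ rounds. Consider the event that in every round
\begin{enumerate}
\item the turn lines of the turn edges assigned to this round are marked, and
\item no other line which contains a plain edge or an endpoint of a turn edge is marked.
\end{enumerate}
On this event, by induction on the rounds, the labels on plain edges never change, and the labels at the ends of a turn edge change only in its own round and as just described. So the route ends up an $(s,t)$-chain. Different assignments give disjoint events, since the turn edges change at different times.

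Now we count the lines in (2), in any one round. At most $d^2b$ lines pass through the ends of turn edges. The plain edges form $b+1$ subpaths. Each of these alternates between $s$ and $t$ and has no bad edge except possibly at its ends, so it lies in a single line. Each plain edge lies on $d-2$ further lines. The total is at most
\[d^2b+(b+1)+(d-2)(a+b+1)\leq N:=(d-2)a+2d^2b+d.\]
Conditioning on one round at a time and summing over the $n^b$ assignments, the probability in \eqref{eq:compare} is at least
\[n^b(\delta/n)^b(1-\delta/n)^{nN}\geq\delta^b(1-\delta)^N\geq(1-\delta)^d\bigl(1-(d-2)\delta\bigr)^a(\delta')^b.\]
This proves \eqref{eq:compare} for small $\epsilon_0$.
\end{proof}

\subsection{Exact diagrams}

We can now improve Lemma \ref{lem:crude}.

\begin{prop}\label{prop:improve}
If $c$ is unmixed with error $\epsilon>0$, there is an unmixed $\tilde c$ with $\err(\tilde c)<\epsilon$ and
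\[\rho_w(c,\tilde c)\lesssim\epsilon^{-2/3}\log(2/\epsilon)\bigl(\epsilon-\err(\tilde c)\bigr).\]
\end{prop}
\begin{proof}
For $\epsilon>\epsilon_0$ this is Lemma \ref{lem:crude}. Otherwise, use the notation of Proposition \ref{prop:short}, and write its lower bound as $4\alpha_0$. So $\alpha_0\gtrsim L\epsilon^2$, and $\alpha_0$ does not depend on $n$. The plan is to stir, repair, and then unmix. Let $\eta>0$ be a small number, to be chosen in terms of $\alpha_0$ and $G$.

Define three $\{0,1\}$-valued local statistics of a labelling $c'$:
\begin{itemize}
\item $\Phi_1(x,c')=1$ if $x$ is the projection of the start of an $(s,t)$-chain for $c'$ with weight at most $L$ and at most $R$ inner vertices.
\item $\Phi_2(x,c')=1$ if $c'_x\neq c_x$.
\item $\Phi_3(x,c')=1$ if some edge at $x$ is mixed for $c'$, or is bad for $c'$ but good for $c$.
\end{itemize}
By Lemma \ref{lem:damage}, $\mathbb E\,\Phi_2(x,\mathbf c)\leq d^2\delta$, and we can choose $n$ so that $\mathbb E\,\Phi_3(x,\mathbf c)\leq\eta\alpha_0$. Then, by monotone convergence, we can choose $R$ so that $\int\mathbb E\,\Phi_1(x,\mathbf c)\,d\mu\geq3\alpha_0$. So
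\[\Phi=\Phi_1-\frac{\alpha_0}{d^2\delta}\Phi_2-\frac1\eta\Phi_3\]
has $\int\mathbb E\,\Phi(x,\mathbf c)\,d\mu\geq\alpha_0$. Lemma \ref{lem:derandom} gives a labelling $c'$ with $\int\Phi(x,c')\,d\mu\geq\alpha_0/2$. Put $\alpha=\int\Phi_1(x,c')\,d\mu$. Then $\alpha_0/2\leq\alpha\leq1$, and
\[\mix(c')\leq\eta,\qquad\err(c')\leq\epsilon+\eta,\qquad\rho_1(c,c')\leq\frac{d^2\delta}{\alpha_0}\alpha\lesssim L\alpha.\]
The last inequality holds because $\delta=\delta^{-2}\epsilon^2\lesssim L^2\epsilon^2$.

The starts counted by $\Phi_1$ have $\nu$-measure between $\alpha/2$ and $\alpha$. So Lemma \ref{lem:repair} gives $c''$ with
\[\mix(c'')\leq\eta,\qquad\err(c'')\leq\epsilon+\eta-\frac{\alpha}{14d},\qquad\rho_w(c',c'')\leq2L\alpha.\]
Finally, Lemma \ref{lem:unmix} gives an unmixed $\tilde c$ with $\rho_w(c'',\tilde c)\lesssim\eta\log(2/\eta)$. If we chose $\eta$ small enough, this forces $\eta+2\rho_1(c'',\tilde c)\leq\alpha_0/(56d)$. Then $\err(\tilde c)\leq\epsilon-\alpha/(28d)$ and $\rho_w(c,\tilde c)\lesssim L\alpha$, as desired.
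\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:fiid}, \ref{thm:treeing}, and \ref{thm:stable}]
The unmixed labellings form a complete metric space under $\rho_w$, and this space is nonempty by Lemma \ref{lem:unmix}. Let
\[\psi(c)=C\int_0^{\err(c)}v^{-2/3}\log(2/v)\,dv.\]
The integrand is decreasing on $(0,1]$, so for large $C$ Proposition \ref{prop:improve} gives the hypothesis of Lemma \ref{lem:descent}. Thus every unmixed labelling with error $\epsilon>0$ is within $\rho_w$-distance $O(\epsilon^{1/3}\log(2/\epsilon))$ of a Cayley diagram. This proves Theorem \ref{thm:treeing}. Theorem \ref{thm:fiid} is the case where $G$ is the Bernoulli graphing.

If $G$ has spectral gap, then $w=1$. By Lemma \ref{lem:unmix}, any labelling with error $\epsilon$ is within $O(\epsilon\log(2/\epsilon))$ of an unmixed labelling, which therefore has error $O(\epsilon\log(2/\epsilon))$. Applying the previous paragraph to this labelling gives Theorem \ref{thm:stable}.
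\end{proof}

\section{Applications and examples}

We start with the transfer theorem. The argument is the lifting construction of \cite[Section 3]{Thornton}, which is also indicated in \cite{Lyons}.

\begin{proof}[Proof of Corollary \ref{cor:transfer}]
An $\aut(T_d)$-factor is in particular a $\Gamma$-factor. Conversely, let $f$ be a $\Gamma$-factor map whose output has $\aut(T_d)$-invariant law. Split the iid labels into two independent iid families $x$ and $y$, and use $x$ to build a Cayley diagram. For each vertex $v$, let $\theta_v:\cay(\Gamma)\rightarrow T_d$ be the isomorphism which sends the identity to $v$ and the standard diagram to ours. Any two of these differ by a translation of $\Gamma$. So $f(y\circ\theta_v)\circ\theta_v\inv$ does not depend on $v$, and it is an $\aut(T_d)$-equivariant function of $(x,y)$. Given $x$, its law is the image of the law of $f(y)$ under an automorphism, which is the law of $f(y)$.
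\end{proof}

For irregular trees, we embed into regular ones. In the case of treeings we need the following fact, due to T\"ornquist \cite{Tornquist} for free actions and to Ioana, Peterson, and Popa \cite[Section 7 and Appendix]{IPP} in general. Given two countable pmp equivalence relations on atomless standard probability spaces, we can identify the spaces by a measure isomorphism so that the relations become freely independent. This means that, off a null set, there is no sequence $z_0,\dots,z_{2j}=z_0$ with $j\geq1$ whose consecutive terms are distinct and alternately related by the two relations.

\begin{proof}[Proof of Corollary \ref{cor:konig}]
For (1), let each vertex $v$ grow $d-\deg(v)$ new branches, so that $T$ becomes a copy of $T_d$. Split the label of $v$ into iid labels for $v$ and its new branches. Color the resulting labelled tree using Theorem \ref{thm:fiid} with $\Gamma=C_2^{*d}$, and restrict to $T$.

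For (2), let $G$ be the treeing. Finite components can be colored directly, so assume that all components are infinite. Then $\mu$ is atomless. Give each vertex $x$ a set of $d-\deg(x)$ stubs, so that the space of stubs has finite positive measure. Let $G'$ be the Bernoulli graphing of $T_d$ with each edge subdivided once, and give each new vertex $d-2$ stubs. Scale the measure on $G'$ so that the two spaces of stubs have equal measure. On each space, say two stubs are related if they lie in the same component. Identify the spaces so that these relations are freely independent, and join each pair of identified stubs into an edge.

After normalizing the measure we have a $d$-regular pmp graph, and it is acyclic by free independence. It is also strongly ergodic. To see this, take sets $Z_n$ whose edge boundaries tend to $0$. The Bernoulli graphing is strongly ergodic, so after taking complements we may assume that the part of $Z_n$ in it has measure tending to $0$. The same is then true of the part within any fixed distance of it, and almost every vertex is within finite distance of it. So Theorem \ref{thm:treeing} gives an edge $d$-coloring, which we restrict to $G$.
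\end{proof}

Theorem \ref{thm:fiid} shows that a torsion free group can have an fiid Cayley diagram even though its Cayley graph has many more automorphisms than the translations. This depends on the marking, and nonamenability alone does not turn approximate diagrams into exact ones.

\begin{prop}
Mark $F_2=\ip{a,b}$ with $\{a^{\pm1},b^{\pm1},b^{\pm2}\}$ and let $Q$ be its Cayley graph. Then $Q$ has an approximate $\aut(Q)$-fiid Cayley diagram, but no exact one.
\end{prop}
\begin{proof}
The $a$-edges, $b^2$-edges, and $b$-edges lie in $0$, $1$, and $2$ triangles respectively, so automorphisms preserve these three classes. Hence a Cayley diagram amounts to a choice of direction for each bi-infinite path of $a$-edges and each bi-infinite path of $b$-edges. Cut these paths at a sparse iid set of edges, and direct each finite piece by comparing the labels of its ends. As the cuts get sparser, this agrees with a Cayley diagram on any given ball with probability tending to $1$.

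Suppose there were an exact fiid diagram. The event that it gives the path $\ip a$ its standard direction is invariant under translation by $a$, so it has probability $0$ or $1$. But the automorphism $a\mapsto a\inv$, $b\mapsto b$ exchanges this event with its complement.
\end{proof}

\section{Open questions}

We used acyclicity to know that a turn line never comes back to the route. We have not been able to remove this assumption.

\begin{prb}
Does every strongly ergodic $d$-regular pmp graph without odd cycles have a measurable proper edge $d$-coloring? Does the Bernoulli graphing of every bipartite nonamenable Cayley graph?
\end{prb}

Our diagram is a limit of labellings, and no vertex can tell at a finite stage that its labels are final.

\begin{prb}
Is the invariant proper edge $3$-coloring of $T_3$ a finitary factor of iid?
\end{prb}

The exponent $1/3$ comes from balancing the cost of stirring against the cost of repairs, and we have no reason to think it is sharp.

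\begin{prb}
What is the best exponent in Theorem \ref{thm:stable}?
\end{prb}

\end{document}
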